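\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bO}{\mathbb{O}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Kb}{{\bar K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\tC}{\tilde C}
\newcommand{\tP}{\tilde P}
\newcommand{\tU}{\tilde U}
\newcommand{\tX}{\tilde X}
\newcommand{\tY}{\tilde Y}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tchar}{char}

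\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Special pieces in good characteristic]{Covers of nilpotent orbits and
Lusztig's conjecture on special pieces in good characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple algebraic group over an algebraically closed field of very
good characteristic. We show that the set of orbits over which the
affinization of a nilpotent orbit cover is smooth is the same as in
characteristic $0$. The proof is uniform, and rests on the rigidity of
projective space under smooth specialization.

Our main application is to the special pieces of the unipotent variety.
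Lusztig conjectured that each of them is the quotient of a smooth variety by a
certain finite group, and Achar and Sage constructed a rationally smooth
candidate for that variety in every good characteristic. Over $\C$, the
conjecture was recently proved by Juteau, Levy, Sommers, and Yu. We prove it in
every good characteristic: the Achar--Sage variety is smooth, and every special
piece is normal, with the same quotient singularities as over $\C$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $G$ be a simple algebraic group over an algebraically closed field $k$ of
good characteristic, and let $O$ be a nilpotent orbit in its Lie algebra. A
connected equivariant \'etale cover $\tilde O \to O$ extends to a finite
morphism
\[
\Spec k[\tilde O] \to \overline{O}
\]
from a normal variety. Over which orbits in $\overline O$ is this variety
smooth? If the answer is known in characteristic $0$, then spreading out gives
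it for all but finitely many primes, but does not say which primes must be
excluded. The difficulty is that normalization need not commute with reduction
modulo $p$.

Our first result is that no very good prime has to be excluded. In very good
characteristic, the orbits are matched with those in characteristic $0$ by their
Bala--Carter labels, and the covers by an isomorphism of component groups
(Lemma~\ref{lem:components}).

\begin{thm}\label{thm:covers}
Assume that $\tchar k$ is very good for $G$, and let $O' \subset \overline O$ be
an orbit. Then $\Spec k[\tilde O]$ is smooth at all points over $O'$ if and only
if the corresponding statement holds in characteristic $0$.
\end{thm}

The theorem was designed for a conjecture of Lusztig. Let $C_1$ be a special
unipotent class of $G$. Its \emph{special piece} $P$ is what remains of
$\overline{C_1}$ when the closures of all smaller special classes are removed.
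In 1981, Lusztig predicted that $P$ is rationally smooth~\cite{lus:green}. In
1989, Kraft and Procesi explained this for the classical groups in
characteristic $0$ by exhibiting $P$ as the quotient of a smooth variety by an
elementary abelian $2$-group~\cite{kp}. In 1997, Lusztig defined a finite
group $F$ that plays this role in all types~\cite{lus:notes}. It is a Coxeter
group, and in the exceptional types it is a symmetric group. The classes in $P$
correspond to the conjugacy classes of parabolic subgroups $H \subset F$; we
write $C_H$ for the class attached to $H$. The following two statements are
Conjectures~1.1 and~1.2 of~\cite{as}, where they are posed in arbitrary good
characteristic.

\begin{conj}[Lusztig]\label{conj:lusztig}
The special piece $P$ is the quotient of a smooth variety by an action of $F$,
in such a way that the points over $C_H$ are those whose stabilizer is conjugate
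to $H$.
\end{conj}

\begin{conj}\label{conj:normal}
The special piece $P$ is normal.
\end{conj}

Achar and Sage produced a candidate for the smooth variety. Let $A$ be the
component group of the centralizer of a point of $C_1$. The group $F$ is a
direct factor of Lusztig's canonical quotient of $A$, so there is a surjection
$A \to F$, and hence a Galois cover $\tC_1 \to C_1$ with group $F$. By
\cite[Theorem~1.3]{as}, this cover extends to a finite morphism
$\rho: \tP \to P$, where $\tP$ is a normal irreducible $(G \times F)$-variety.
The quotient $\tP/F$ is the normalization of $P$, and
\begin{equation}\label{eqn:stab}
\rho^{-1}(C_H) = \{ y \in \tP \mid
\text{the stabilizer of $y$ in $F$ is conjugate to $H$} \}.
\end{equation}
The same theorem states that $\tP$ is rationally smooth, and that it is
Gorenstein if $\tchar k = 0$.

Over $\C$, both conjectures are now theorems. Fu, Juteau, Levy, and Sommers
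determined the transverse singularity of $P$ along its minimal class and deduced
normality in the exceptional types~\cite{fjls:local}. Juteau, Levy, Sommers, and
Yu then proved Lusztig's conjecture, including the smoothness of
$\tP$~\cite{jlsy}; see also~\cite{yu}. In positive characteristic, we know only
of partial results. Certain class closures are normal by work of
Thomsen~\cite{thomsen} and Xiao--Shu~\cite{xs} (compare \cite[\S8]{as}), and
several of the slice computations in~\cite{fjls:local} are carried out in
characteristic $p$ under restrictions on $p$.

We settle both conjectures in every good characteristic. In type $A$, each
special piece is a single class, and there is nothing to prove. In the other
types, good primes are very good, so $P$ and $\tP$ are unaffected by central
isogenies. We may therefore take $G$ to be simply connected. Let $\fh$ denote
the reflection representation of the symmetric group $\fS_n$.

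\begin{thm}\label{thm:main}
Let $G$ be simple and simply connected, over an algebraically closed field $k$
of good characteristic, and let $P$ be a special piece of $G$.
\begin{enumerate}
\item The variety $\tP$ is smooth.\label{it:smooth}
\item The variety $P$ is normal, and $\rho$ induces an isomorphism
$\tP/F \simeq P$. Thus, Conjectures~\ref{conj:lusztig} and~\ref{conj:normal}
hold.\label{it:normal}
\item There is a transverse slice in $P$ to its minimal class that is isomorphic
to
\[
\prod_{i=1}^r \bigl(\fh^{\oplus 2m_i}/\fS_n\bigr),
\]
where $n, r, m_1, \ldots, m_r$ are the same as in characteristic $0$. In
particular, $P$ is Gorenstein, and it is strongly F-regular if $\tchar k >
0$.\label{it:slice}
\item The map $A \to F$ has a section whose image $I$ has the following
property. The normalization of $P$ in the cover of $C_1$ attached to a subgroup
$N \subset A$ is smooth if and only if $N$ meets every conjugate of $I$
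trivially.\label{it:covers}
\end{enumerate}
\end{thm}

Theorem~\ref{thm:covers} is proved by descending induction on $O'$, using a
transverse slice over the Witt vectors of $k$. The inductive hypothesis makes
the projectivized slice of the cover into a smooth family. If one fiber of that
family is a projective space, then so is the other. Parts~\eqref{it:smooth}
and~\eqref{it:covers} of Theorem~\ref{thm:main} follow from this. Normality
needs a second argument, because we must show that the coordinate ring of the
integral slice of $P$ contains every $F$-invariant function. The Poisson bracket
supplies the invariants of degree $2$, which suffices for all but nine special
pieces. For those nine, we obtain the remaining generators from a count of
weights that can be done by hand.

The characteristic $0$ results of~\cite{fjls:local, jlsy} are an input to
Theorem~\ref{thm:main}, and we do not reprove them. What we use from those
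papers is stated in Theorem~\ref{thm:char0}.

\section{Cones over a Discrete Valuation Ring}
\label{sect:cones}

From now on, $k$ has characteristic $p > 0$. Let $\bO$ be the ring of Witt
vectors of $k$, let $K$ be its fraction field, and let $\Kb$ be an algebraic
closure of $K$. The letter $\bF$ stands for either $k$ or $\Kb$, and subscripts
denote base change.

In this section, we give a criterion for a graded $\bO$-algebra to be a
polynomial ring. The first lemma is the classical argument behind the
characterization of projective space due to Goren~\cite{goren},
Kobayashi--Ochiai~\cite{ko}, and Fujita~\cite{fujita}.

\begin{lem}\label{lem:bpf}
Let $Z$ be an integral Cohen--Macaulay projective $k$-scheme of dimension $d$,
and let $\cL$ be an ample line bundle with $(\cL^d) = 1$. Then any subspace
$E \subset H^0(Z,\cL)$ of dimension at least $d+1$ generates $\cL$.
\end{lem}
\begin{proof}
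This is clear if $d = 0$. Otherwise, let $D$ be the divisor of a nonzero section
$s \in E$. It has degree $1$ with respect to $\cL$, so it is irreducible and
generically reduced. It is also Cohen--Macaulay, and hence integral. Since
$H^0(Z,\cO_Z) = k$, the restriction map $E \to H^0(D,\cL|_D)$ has kernel $ks$.
By induction, $E$ has no base point on $D$, and $s$ does not vanish elsewhere.
\end{proof}

\begin{defn}
A \emph{cone of dimension $m$} over $\bO$ is a scheme $Y = \Spec R$, where
$R = \bigoplus_{d \ge 0} R_d$ is a normal graded domain, finitely generated over
$R_0 = \bO$, and $\dim Y_K = m$. Its \emph{vertex} is the section defined by the
ideal $R_+ = \bigoplus_{d>0} R_d$. The complement of the vertex is denoted $Y^*$.
\end{defn}

We always let $\Gm$ act on $\bA^m$ by scalar multiplication.

\begin{prop}\label{prop:rigid}
Let $Y = \Spec R$ be a cone of dimension $m \ge 2$ such that $Y^*$ is smooth over
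$\bO$. Suppose that for one of the two fields $\bF$, the fiber $Y^*_\bF$ is
$\Gm$-equivariantly isomorphic to a disjoint union of copies of
$\bA^m_\bF \smallsetminus \{0\}$. Then $R = \Sym_\bO R_1$.
\end{prop}
\begin{proof}
Let $Q = \Proj R$. Let $\ell$ be any prime, possibly $p$. Since $\mu_\ell$ is
linearly reductive, the fixed-point scheme $(Y^*)^{\mu_\ell}$ is smooth over
$\bO$ \cite[Proposition~A.8.10]{cgp}, so its image in $\Spec \bO$ is open. This
scheme is cut out by the $R_d$ with $\ell \nmid d$. Its image is therefore also
the image of a closed subset of $Q$, and so it is closed. By hypothesis, the
image misses a point. Thus $(Y^*)^{\mu_\ell}$ is empty.

It follows that at each point of $Y^*$, the degrees of the nonvanishing
homogeneous elements of $R$ have no common factor. So $Y^*$ is covered by sets
$\Spec R[1/f]$, with $f$ homogeneous, for which $R[1/f]$ has a unit of degree
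$1$. Hence $\cL = \cO_Q(1)$ is an ample line bundle, and $Y^* \to Q$ is the
associated $\Gm$-torsor. In particular, $Q$ is smooth and projective over $\bO$.
Since $R$ is normal and the vertex has codimension at least $2$, we have
\[
R_d = H^0(Q,\cL^{\otimes d}) \qquad\text{for all $d$.}
\]
The case $d = 0$ and Zariski's connectedness theorem show that both geometric
fibers of $Q$ are connected. Therefore
$(Q_\bF,\cL_\bF) \simeq (\bP^{m-1}_\bF,\cO(1))$ for the given field $\bF$. By
flatness, $\cL$ has degree $1$ on both fibers.

We claim that $R_1$ has rank $m$ and generates $\cL_k$. If $\bF = \Kb$, the rank
is $m$ by flat base change, and Lemma~\ref{lem:bpf} applies to the subspace
$R_1/pR_1 \subset H^0(Q_k,\cL_k)$. If $\bF = k$, then $H^1(Q_k,\cL_k) = 0$, so
$R_1/pR_1 = H^0(Q_k,\cL_k)$, and the claim again follows.

As $Q$ is proper, $R_1$ generates $\cL$ everywhere. It defines a morphism
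$Q \to \bP^{m-1}_\bO$ under which $\cO(1)$ pulls back to $\cL$. This morphism is
finite because $\cL$ is ample, and birational because $\cL_K$ has degree $1$.
Its target is normal, so it is an isomorphism. The displayed formula now gives
$R = \Sym R_1$.
\end{proof}

The hypothesis on $Y^*_\bF$ will be checked by means of a familiar observation.

\begin{lem}\label{lem:weights}
Let $D$ be a smooth affine $\bF$-variety whose coordinate ring is nonnegatively
graded, with $\bF[D]_0 = \bF$. Suppose that some $\Gm$-stable open set, whose
complement has codimension at least $2$, carries a nondegenerate $2$-form of
degree $2$. Then $D$ is $\Gm$-equivariantly isomorphic to $\bA^m_\bF$, where
$m = \dim D$.
\end{lem}
\begin{proof}
Since $D$ is smooth at its vertex, $\bF[D]$ is a polynomial ring on homogeneous
generators of positive degree. The form extends to $D$. It remains
nondegenerate, because its Pfaffian has no zero in codimension $1$. At the
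vertex, it pairs the tangent vectors of weight $a$ perfectly with those of
weight $2-a$. All weights are positive, so all are equal to $1$.
\end{proof}

\section{Notation and Preliminaries}
\label{sect:notation}

Henceforth, $G$ denotes a split simple group scheme over $\bO$ for which $p$ is
very good; the group of the introduction is $G_k$. Let $T$ be a split maximal
torus. The Lie algebra $\fg$ carries a perfect invariant symmetric form
$\langle\ ,\ \rangle$, namely the trace form in the classical types and the
Killing form in the exceptional types (see~\cite[Lemma~2.1]{ahr}). We also regard
$\fg$ as an affine space over $\bO$, and we write $\ell_a$ for the function
$\langle a, \cdot\rangle$.

We first recall some standard facts about nilpotent orbits in very good
characteristic; see~\cite[\S\S2, 4, 5]{jantzen} and~\cite{premet}. A Bala--Carter
label determines a Levi subgroup $L \supset T$ and a cocharacter $\lambda$ of
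$T$, and hence gradings $\fg = \bigoplus \fg(i)$ and $\fl = \bigoplus \fl(i)$.
Choose $e \in \fl(2)$ lifting a generic element of $\fl_k(2)$. For both fields
$\bF$, the element $e_\bF$ is distinguished in $\fl_\bF$, its orbit has the given
label, and $\lambda$ is an associated cocharacter. Moreover:
\begin{enumerate}
\item[(a)] The centralizer $G^e_\bF$ is smooth. The map
$\ad e: \fg_\bF(i) \to \fg_\bF(i+2)$ is injective for $i \le -1$ and surjective
for $i \ge -1$.
\item[(b)] The orbit of $e_\bF$ has even dimension, and its closure is
$G_\bF \cdot \fg_\bF({\ge}2)$.
\item[(c)] The group $G^e_\bF$ is the semidirect product of a connected unipotent
group and the centralizer $G^{e,\lambda}_\bF$ of $e$ and $\lambda$. The identity
component of $G^{e,\lambda}_\bF$ is reductive. If $T_e$ denotes the maximal
central torus of $L$, then $(T_e)_\bF$ is a maximal torus of $G^{e,\lambda}_\bF$.
\end{enumerate}
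We fix one such $e$ for each label, and call these elements the
\emph{representatives}. By~(a), $[\fg,e]$ is a direct summand of $\fg$, and the
formation of $\fg^e = [\fg,e]^\perp \subset \fg({\ge}0)$ commutes with base
change. In particular, the orbits of $e_k$ and $e_\Kb$ have the same dimension.

Next, we recall the integral Slodowy slices of
Achar--Hardesty--Riche~\cite[\S3]{ahr}. Choose a complement $\fv$ to $[\fg,e]$
that is stable under $T_e$ and $\lambda$, and let $S = e + \fv$. Then $T_e$ acts
on $S$, and so does $\Gm$, by the formula
\[
t * y = t^2\, \lambda(t)^{-1} \cdot y.
\]
We have $\fg = \fg^e \oplus \fv^\perp$, and $a \mapsto \ell_a$ gives a
$T_e$-equivariant isomorphism
\begin{equation}\label{eqn:OS}
\Sym \fg^e \simeq \bO[S], \qquad\text{with $\fg^e(i)$ in degree $i+2$.}
\end{equation}
Since these degrees are positive, every nonempty closed $\Gm$-stable subset of
$S$ contains the point $e_k$. The action map $G \times S \to \fg$ is smooth at
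$(1,e_k)$, and so it is smooth everywhere. It follows that $S_\bF$ meets exactly
those nilpotent orbits whose closure contains $e_\bF$. It meets the orbit of
$e_\bF$ in a finite $\Gm$-stable set, that is, in $e_\bF$ alone.

Now fix a representative $x$, with cocharacter $\lambda_x$. Let $X \subset \fg$
be the closure of the orbit of $x_K$, with the reduced scheme structure. It is
integral, flat over $\bO$, and stable under $G$ and under dilations. At this
point, we do not know that $X_k$ is reduced. For any representative $e$, with
slice $S$, we put
\[
Y = S \times_\fg X.
\]
The proof of part~\eqref{it:orbit} below adapts the proof of the smoothness of
$G^x$ in~\cite{ahr}.

\begin{lem}\label{lem:closure}
\begin{enumerate}
\item The underlying set of $X_\bF$ is the closure of the orbit of
$x_\bF$.\label{it:fibers}
\item The action map $G \times Y \to X$ is smooth, and $Y$ is reduced and flat
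over $\bO$. We have $e_k \in X$ if and only if $e_K \in X$.\label{it:Y}
\item The orbit map $G \to X$, $g \mapsto g \cdot x$, is smooth. Thus $G^x$ is
smooth over $\bO$, and $U = G/G^x$ is an open subscheme of $X$, smooth over
$\bO$.\label{it:orbit}
\end{enumerate}
\end{lem}
\begin{proof}
Let $G({\ge}0)$ be the parabolic subgroup defined by $\lambda_x$. The map
$G \times^{G(\ge 0)} \fg({\ge}2) \to \fg$ is proper, and its source is integral
and flat over $\bO$. By~(b), its image is $X$, and the fibers of the image are
the two orbit closures. This proves~\eqref{it:fibers}.

The map $G \times Y \to X$ is a base change of $G \times S \to \fg$, so it is
smooth. Hence $G \times Y$, and therefore $Y$, is reduced and flat. If
$e_k \in X$, then $Y$ is nonempty. By flatness, $Y_K$ is then a nonempty closed
$\Gm$-stable subset of $S_K$, so it contains $e_K$. The converse holds because
$X$ is closed.

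Finally, take $e = x$. Then $Y$ is reduced and is supported on the section $x$,
so it is that section. Now~\eqref{it:orbit} is a special case of~\eqref{it:Y}.
\end{proof}

We write $e \le x$ if $e_k \in X$. By the lemma, this is the closure order in
both characteristics. Suppose that $e \le x$, and let $m$ be the difference of
the dimensions of the two orbits. Then $Y_\bF$ has pure dimension $m$. The open
set $Y^\circ = Y \cap U$ is dense in $Y$ and smooth over $\bO$, and its
complement has codimension at least $2$ in each fiber.

The scheme $U$ carries the Kirillov--Kostant symplectic form relative to $\bO$.
We choose its sign so that $\{\ell_a,\ell_b\} = \ell_{[a,b]}$ on $U$. The next
lemma is the integral form of a well-known property of Slodowy
slices (see~\cite[\S3]{gg}).

\begin{lem}\label{lem:poisson}
The Kirillov--Kostant form restricts to a $T_e$-invariant symplectic form of
degree $2$ on $Y^\circ$. The resulting Poisson bracket preserves the subring
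$\bO[Y] \subset \bO[Y^\circ]$, and it satisfies
$\{\ell_a,\ell_b\} = \ell_{[a,b]}$ for $a, b \in \fg^e(0)$.
\end{lem}
\begin{proof}
The form on $U$ is $G$-invariant and has weight $1$ for dilations, which gives
the invariance and the degree. Let $(z_i)$ be a basis of $\fv^\perp$ consisting
of weight vectors for $\lambda$. The slice $S$ is cut out by the functions
$\ell_{z_i} - \ell_{z_i}(e)$. Let $\Delta = (\ell_{[z_i,z_j]}|_S)$ be the matrix of
their brackets. It is invertible at $e_k$, because $\fv_k^\perp$ is a complement
to the radical $\fg^e_k$ of the form $\langle e_k, [\ ,\ ]\rangle$. The zero set
of $\det \Delta$ is $\Gm$-stable, so $\Delta$ is invertible over $\bO[S]$.
Therefore $Y^\circ$ is a symplectic subscheme of $U$, and its bracket is given by
Dirac's formula
\[
\{\ell_a,\ell_b\} = \ell_{[a,b]} -
\sum_{i,j} \ell_{[a,z_i]} (\Delta^{-1})_{ij}\, \ell_{[z_j,b]}.
\]
The right-hand side lies in $\bO[Y]$. If $a,b \in \fg^e(0)$, then
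$\ell_{[a,z_i]}$ and $\ell_{[z_j,b]}$ vanish at $e$, so the sum lies in
$(\bO[Y]_+)^2$. By~\eqref{eqn:OS}, this ideal is concentrated in degrees at least
$4$. The other two terms have degree $2$, so the sum is zero.
\end{proof}

\section{Covers of Nilpotent Orbits}
\label{sect:covers}

In this section, we prove Theorem~\ref{thm:covers}. We keep the notation $x$,
$X$, $U$. The component groups of $G^x_k$ and $G^x_\Kb$ have the same order, by
McNinch--Sommers~\cite{ms} for adjoint groups and by
Hardesty~\cite[Theorem~1.8]{hardesty} in general. The following refinement is
also essentially in~\cite{hardesty}. Let $(G^x)^\circ$ be the open subgroup
scheme of $G^x$ whose fibers are the identity components.

\begin{lem}\label{lem:components}
The quotient $G^x/(G^x)^\circ$ is a finite constant group $A$. In particular, $A$
is the component group of both $G^x_k$ and $G^x_\Kb$.
\end{lem}
\begin{proof}
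The group scheme $Z = G^{x,\lambda_x}$ is the fixed-point scheme of a torus
acting on $G^x$, so it is smooth and affine. Its fibers have reductive identity
components, so $Z^\circ$ is closed in $Z$ by~\cite[Proposition~3.1.3]{conrad}. By
Hensel's lemma, we may choose one point of $Z(\bO)$ through each component of
$Z_k$. Since $Z^\circ$ is closed, these points lie in distinct components of
$Z_\Kb$. By~(c) and the equality of orders, they represent each component of
$G^x_\bF$ exactly once, for both fields. Thus $G^x$ is the disjoint union of the
corresponding translates of $(G^x)^\circ$.
\end{proof}

Let $N \subset A$ be a subgroup, let $G^x_N \subset G^x$ be its preimage, and let
$\tU = G/G^x_N$. This is the finite \'etale cover of $U$ associated with the
torsor $G \to U$ and the set $A/N$. Every connected equivariant \'etale cover of
$U_\bF$ is of the form $\tU_\bF$ for some $N$. Let $\tX$ be the normalization of
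$X$ in the function field of $\tU$. It is finite over $X$, and the preimage of
$U$ is $\tU$.

Since $\tX$ is integral and flat over $\bO$, both of its fibers are
equidimensional, of the same dimension. By finiteness, the complement of
$\tU_\bF$ in $\tX_\bF$ has codimension at least $2$. Hence the normalization of
$(\tX_\bF)_{\mathrm{red}}$ is
\[
\tX^\nu_\bF = \Spec \bF[\tU_\bF].
\]
These are the two varieties compared in Theorem~\ref{thm:covers}.

The cocharacter $\lambda_x$ normalizes $G^x_N$, and right multiplication by
$\lambda_x(t)$ lifts the dilation $y \mapsto t^2 y$ from $U$ to $\tU$. This lift
commutes with $G$ and with deck transformations. All these actions extend to
$\tX$ and to $\tX^\nu_\bF$, because normalization commutes with smooth base
change. Consequently, for $e \le x$, the actions of $T_e$ and $\Gm$ on $Y$ lift
to
\[
\tY = \tX \times_X Y.
\]
The map $G \times \tY \to \tX$ is smooth. Thus $\tY$ is normal and flat over
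$\bO$, with fibers of pure dimension $m$. The preimage $\tY^\circ$ of $Y^\circ$
is \'etale over $Y^\circ$, so it is smooth over $\bO$ and has a symplectic form
of degree $2$. Its complement has codimension at least $2$ in each fiber.

\begin{lem}\label{lem:is-cone}
Each connected component of $\tY$ is a cone of dimension $m$. As a set, the
preimage of the section $e$ in $\tY$ is the union of the vertices.
\end{lem}
\begin{proof}
The coordinate ring $R$ of a component is a normal $\Z$-graded domain, finite
over $\bO[Y]$. A homogeneous equation of integral dependence shows that an
element of negative degree is nilpotent, and hence zero. The ring $R/\bO[Y]_+R$
is finite over $\bO$, so its elements of positive degree are nilpotent. This
gives the second assertion. It also shows that the normal domain $R_0$ is finite
over $\bO$, so that $R_0$ is a discrete valuation ring with residue field $k$.
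Now $R/pR$ is generically reduced, since $\tY^\circ_k$ is smooth and dense in
$\tY_k$. Therefore $p$ is a uniformizer of $R_0$, and $R_0 = \bO$.
\end{proof}

Theorem~\ref{thm:covers} is contained in the following statement.

\begin{thm}\label{thm:transfer}
For a representative $e \le x$, the following conditions are equivalent:
\begin{enumerate}
\item $\tX^\nu_\Kb$ is smooth at all points over $e_\Kb$.\label{it:tr1}
\item $\tX^\nu_k$ is smooth at all points over $e_k$.\label{it:tr2}
\item $\tX \to \Spec \bO$ is smooth at all points over the section
$e$.\label{it:tr3}
\item Each connected component $\Spec R$ of $\tY$ satisfies
$R = \Sym R_1$.\label{it:tr4}
\end{enumerate}
\end{thm}
\begin{proof}
Condition~\eqref{it:tr4} implies~\eqref{it:tr3} because $G \times \tY \to \tX$ is
smooth. Condition~\eqref{it:tr3} implies~\eqref{it:tr1} and~\eqref{it:tr2} because
$\tX^\nu_\bF \to \tX_\bF$ is an isomorphism over the smooth locus of $\tX_\bF$.
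Assume, then, that $\tX^\nu_\bF$ is smooth over $e_\bF$ for one of the two fields.
We prove~\eqref{it:tr4} by induction on $m$. If $m = 0$, then $e = x$ and $\tY$
is finite \'etale over $\bO$, so $R = \bO$. We may thus assume that $m \ge 2$.

The singular locus of $\tX^\nu_\bF$ has closed $G_\bF$-stable image in $X_\bF$.
This image does not contain $e_\bF$, so it contains no $e'_\bF$ with
$e \le e' \le x$. By induction, \eqref{it:tr3} holds for every $e'$ with
$e < e' \le x$. Thus $\tX$ is smooth over $\bO$ at all points lying over the
orbits of these $e'$, in \emph{both} fibers. Every geometric point of $Y$ outside
the section $e$ belongs to one of these orbits. Hence, if $Y_1$ is a component of
$\tY$, then $Y_1^*$ is smooth over $\bO$.

Let $D = \tX^\nu_\bF \times_{\tX} Y_1$. The map $G_\bF \times D \to \tX^\nu_\bF$ is
smooth, and its image lies in the smooth locus. So $D$ is smooth, of pure
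dimension $m$. The map $D \to (Y_1)_\bF$ is finite and $\Gm$-equivariant, and it
is an isomorphism over $(Y_1^*)_\bF$. As in Lemma~\ref{lem:is-cone}, the
coordinate ring of each component of $D$ is nonnegatively graded, with $\bF$ in
degree $0$, and the complement of $(Y_1^*)_\bF$ in $D$ consists of the vertices.
Apply Lemma~\ref{lem:weights} to the symplectic form on $\tY^\circ_\bF$. We find
that $(Y_1^*)_\bF$ is a disjoint union of copies of
$\bA^m_\bF \smallsetminus \{0\}$. Proposition~\ref{prop:rigid} now
gives~\eqref{it:tr4}.
\end{proof}

\begin{rmk}\label{rmk:stabilizers}
When these conditions hold, the points of $\tX^\nu_\bF$ over $e_\bF$ correspond
to the components of $\tY$, for both fields. So their stabilizers in the group of
deck transformations are also independent of the characteristic.
\end{rmk}

\section{Smoothness of $\tP$}
\label{sect:tP}

In this section, we prove parts~\eqref{it:smooth} and~\eqref{it:covers} of
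Theorem~\ref{thm:main}. We assume that $G$ is simply connected and not of type
$A$. By means of a Springer isomorphism (see~\cite[\S9]{br}), we identify the
unipotent variety of $G_k$ with its nilpotent variety. Let $x$ be the
representative of $C_1$, and let $e$ be that of the minimal class in $P$. We may
assume that $e \ne x$.

The Bala--Carter labels of the special classes are the same in all good
characteristics (see~\cite[Chapter~13]{carter}), and so is the closure order.
Hence the same is true of the labels of the classes in $P$. The isomorphism type
of $F$ is also independent of the characteristic, since it is determined by the
type of $G$ and the number of classes in $P$. Note that the image of
$G_k \times Y_k \to X_k$ is exactly $P$.

We will use the following results. The first part is the Main Theorem
of~\cite{fjls:local}; for the list of cases, see also~\cite[\S6]{lus:notes}. The
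second part follows from the main theorem of~\cite{jlsy}, and is stated in the
introduction to that paper.

\begin{thm}[\cite{fjls:local, jlsy}]\label{thm:char0}
Let $P_\C$ be the special piece over $\C$ corresponding to $P$.
\begin{enumerate}
\item The Slodowy slice in $P_\C$ to its minimal orbit is isomorphic to
$V/\Gamma$, where $\Gamma = (\fS_n)^r \simeq F$ and
$V = \bigoplus_{i=1}^r \fh_i^{\oplus 2m_i}$. Here $\fh_i$ is the reflection
representation of the $i$th factor, and $m_i \ge 1$. In particular, $P_\C$ is
normal. We have $n = 2$, except for the nine pieces in Table~\ref{tbl:pieces}, for
which $r = 1$.
\item The normalization of $P_\C$ in the universal cover of its open orbit is
smooth.
\end{enumerate}
\end{thm}

By the Lefschetz principle, these statements hold over $\Kb$ as well.

\begin{table}
\begin{center}
\begin{tabular}{|l|l|l|c|}
\hline
Group & Special class & Minimal class & $n$ \\
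\hline
$G_2$ & $G_2(a_1)$ & $A_1$ & $3$ \\
$E_6$, $E_7$, $E_8$ & $D_4(a_1)$ & $2A_2+A_1$ & $3$ \\
$E_8$ & $D_4(a_1)+A_1$ & $2A_2+2A_1$ & $3$ \\
$E_7$ & $E_7(a_5)$ & $A_5+A_1$ & $3$ \\
$E_8$ & $E_8(b_5)$ & $E_6+A_1$ & $3$ \\
$F_4$ & $F_4(a_3)$ & $A_2+\tilde A_1$ & $4$ \\
$E_8$ & $E_8(a_7)$ & $A_4+A_3$ & $5$ \\
\hline
\end{tabular}
\end{center}
\caption{The special pieces with $n \ge 3$}
\label{tbl:pieces}
\end{table}

From now on, $\tX$ and $\tY$ are formed with respect to the trivial subgroup of
$A$, so that $A$ acts on both. Let $\hat P \subset \tX^\nu_k$ be the preimage of
$P$. Fix a component $\Spec R$ of $\tY$, and let $I \subset A$ be its stabilizer.

\begin{prop}\label{prop:local}
\begin{enumerate}
\item The variety $\hat P$ is smooth, and $R = \Sym R_1$.\label{it:loc1}
\item The group $A$ permutes the components of $\tY$ transitively. The map
$\bO[Y] \to R^I$ is finite and injective, and it becomes an isomorphism over
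$K$.\label{it:loc2}
\item There is an isomorphism $I \simeq \Gamma$ under which the representation
$R_1 \otimes \Kb$ has the same character as $V$.\label{it:loc3}
\end{enumerate}
\end{prop}
\begin{proof}
Part~\eqref{it:loc1} follows from Theorems~\ref{thm:char0}
and~\ref{thm:transfer}.

The quotient $\tX/A$ is the normalization of $X$. By smooth base change along
$G \times Y \to X$, the quotient $\tY/A$ is the normalization of $Y$. The scheme
$Y_K$ is normal by Theorem~\ref{thm:char0}, and it is connected because $\Gm$
contracts it to $e_K$. Thus $A$ is transitive on the components, and
$K[Y_K] = R^I \otimes K$. Since $\bO[Y]$ is torsion-free, we obtain~\eqref{it:loc2}.

The group $A$ acts freely on $\tY^\circ$. Hence $I$ acts on $R_1 \otimes \Kb$
faithfully and without pseudo-reflections. The same holds for the action of
$\Gamma$ on $V$. All the data over $\Kb$ are defined over a finitely generated
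subfield, which we embed in $\C$; let $V'$ be the resulting complex form of the
dual of $R_1$. Any transverse slice gives a local analytic product decomposition
of $P_\C$. So the germ of $P_\C$ at a point of its minimal orbit is isomorphic to
the germs at $0$ of both $\C^d \times V'/I$ and $\C^d \times V/\Gamma$, where $d$
is the dimension of that orbit. By a theorem of Prill~\cite{prill}, two finite
linear groups without pseudo-reflections are conjugate if their quotient germs
are isomorphic. This gives an isomorphism $I \simeq \Gamma$ under which
$\C^d \oplus V' \simeq \C^d \oplus V$. Since $V$ is self-dual, \eqref{it:loc3}
follows.
\end{proof}

For a subgroup $N \subset A$, the normalization of $P$ in the corresponding cover
of $C_1$ is $\hat P/N$.

\begin{prop}\label{prop:subcovers}
The variety $\hat P/N$ is smooth if and only if $N$ meets every conjugate of $I$
trivially.
\end{prop}
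\begin{proof}
Every closed point of $\hat P$ is a $G_k$-translate of a point of $\tY_k$. The
stabilizer in $A$ of such a point preserves the component of $\tY$ that contains
it, and so lies in a conjugate of $I$. On the other hand, the conjugates of $I$
are the stabilizers of the vertices. Thus the stated condition means that $N$
acts freely on $\hat P$. In that case, $\hat P/N$ is smooth. Conversely, suppose
that $\hat P/N$ is smooth. The Galois cover $\hat P \to \hat P/N$ is \'etale in
codimension $1$. By purity of the branch locus, it is \'etale everywhere, so the
action is free.
\end{proof}

\begin{prop}\label{prop:tP-smooth}
The composition $I \to A \to F$ is an isomorphism, and $\tP$ is smooth.
\end{prop}
\begin{proof}
Let $N$ be the kernel of $A \to F$. Then $\tP = \hat P/N$, since both are the
normalization of $P$ in $\tC_1$. By the case $H = F$ of~\eqref{eqn:stab}, the
group $F$ fixes a point of $\tP$. The stabilizer in $A$ of a point of $\hat P$
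above it maps onto $F$. That stabilizer lies in a conjugate of $I$, so $I$ maps
onto $F$. By Proposition~\ref{prop:local}, we have $|I| = |F|$. Hence $I \to F$
is an isomorphism, and the normal subgroup $N$ meets every conjugate of $I$
trivially. Now apply Proposition~\ref{prop:subcovers}.
\end{proof}

\begin{rmk}
The same argument shows that $\hat P/N$ is smooth for every normal complement $N$
to $I$ in $A$. By Remark~\ref{rmk:stabilizers}, the stabilizers in $A/N$ over
each class are the same as in characteristic $0$. Once we know that $P$ is
normal, it follows that all the solutions to Lusztig's conjecture given by the
main theorem of~\cite{jlsy} have counterparts over $k$.
\end{rmk}

\section{Normality of Special Pieces}
\label{sect:normal}

We retain the notation of the preceding section, and we put $B = R^I$. By
Proposition~\ref{prop:local}, $\bO[Y]$ is a graded subring of $B$, and the
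quotient $B/\bO[Y]$ is $p$-power torsion. The rest of Theorem~\ref{thm:main}
comes down to the vanishing of this quotient.

\begin{prop}\label{prop:equal}
We have $\bO[Y] = B$.
\end{prop}

We first describe generators of $B$. Lemma~\ref{lem:degree2} then treats those of
degree $2$, which is enough when $n = 2$, and in particular for the classical
groups. Lemmas~\ref{lem:extremal} and~\ref{lem:count} deal with the pieces in
Table~\ref{tbl:pieces}.

Since $p$ is good, we have $p > n$ in every case, so $|I|$ is a unit in $\bO$.
Identify $I$ with $(\fS_n)^r$, and take $\fh$ to be the $\bO$-module generated by
$\xi_1, \ldots, \xi_n$ subject to $\sum \xi_a = 0$. Its reduction modulo $p$ is
irreducible, and it has a perfect invariant symmetric form. By
Proposition~\ref{prop:local}, the isotypic decomposition of $R_1$ is
\[
R_1 = \bigoplus_{i=1}^r \fh_i \otimes W_i,
\]
where $W_i$ is free of rank $2m_i$. The symplectic form on
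$\tY^\circ \cap \Spec R$ extends to a symplectic form on $\Spec R$, as in
Lemma~\ref{lem:weights}. It has degree $2$, so its coefficients are constant.
Thus $R$ has a Poisson bracket that extends the one on $\bO[Y]$ and restricts to
a perfect $(I \times T_e)$-invariant alternating form on $R_1$. This gives a
perfect alternating form on each $W_i$, and $T_e$ acts through
$\prod \Sp(W_i)$. Since $2$ is a unit, the bracket identifies $R_2$ with
$\fsp(R_1)$. Taking invariants, we get an isomorphism of Lie algebras
\[
B_2 \simeq \bigoplus_{i=1}^r \fsp(W_i).
\]

For each $i$, the polarized power sums define $\fsp(W_i)$-equivariant maps
\[
\psi_d: \Sym^d W_i \to B_d, \qquad
\psi_d(u_1 \cdots u_d) =
\sum_{a=1}^n (\xi_a \otimes u_1) \cdots (\xi_a \otimes u_d).
\]
Over any ring in which $n!$ is invertible, the invariants of $\fS_n$ on several
copies of its permutation representation are generated by the polarized power
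sums of degree at most $n$. (This is Weyl's theorem, as extended by
Richman~\cite{richman}.) Since taking $I$-invariants is exact and $\psi_1 = 0$,
we conclude:
\begin{equation}\label{eqn:generators}
\text{$B$ is generated by the $\psi_d(\Sym^d W_i)$ with $2 \le d \le n$ and
$1 \le i \le r$.}
\end{equation}

\begin{lem}\label{lem:degree2}
The weights of $T_e$ on $\bigoplus W_i$ have multiplicity one, and are of the form
$\pm\epsilon_1, \pm\epsilon_2, \ldots$ with the $\epsilon_j$ linearly
independent. Moreover, $B_2 \subset \bO[Y]$.
\end{lem}
\begin{proof}
Let $\fc = \fg^e(0)$, so that $\fc_\bF$ is the Lie algebra of
$G^{e,\lambda}_\bF$. By~\eqref{eqn:OS} and Lemma~\ref{lem:poisson}, the map
$\phi: \fc \to B_2$, $a \mapsto \ell_a$, is a $T_e$-equivariant homomorphism of Lie
algebras with image $\bO[Y]_2$. It is surjective over $\Kb$. So it identifies
$B_2 \otimes \Kb$ with a semisimple ideal of the reductive Lie algebra
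$\fc_\Kb$. As $(T_e)_\Kb$ is a maximal torus of $G^{e,\lambda}_\Kb$, it maps onto
a maximal torus of $\prod \Sp(W_i)_\Kb$. This proves the first assertion.

Each $W_i$ therefore has a symplectic basis of weight vectors over $\bO$, and the
nonzero weight spaces of $B_2$ are its usual root spaces. They generate $B_2$ as
a Lie algebra, so it suffices to show that they lie in the image of $\phi$.

Let $\beta$ be a root of $B_2$. The weight spaces of weights $\pm\beta$ have rank
one in both $\fc$ and $B_2$. Choose bases $c_\pm$ and $b_\pm$ for them,
respectively, and write $\phi(c_\pm) = t_\pm b_\pm$ with $0 \ne t_\pm \in \bO$.
There are $u, u' \in \bO$ such that
\[
[[c_+,c_-],c_+] = u\, c_+ \qquad\text{and}\qquad [[b_+,b_-],b_+] = u' b_+.
\]
By~(c), the reductions of $c_\pm$ are opposite root vectors for a reductive group
over $k$. Since $p \ne 2$, it follows that $u$ is a unit. Applying $\phi$ to the
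first equation gives $t_+t_-u' = u$. Hence $t_+$ is a unit.
\end{proof}

By~\eqref{eqn:generators}, this proves Proposition~\ref{prop:equal} when $n = 2$.
For the next two lemmas, assume that $n \ge 3$. Then $r = 1$, and we write
$W = W_1$. Let $\epsilon = \epsilon_1$, let $w$ be a basis of the corresponding
weight space of $W$, and put $s_d = \psi_d(w^d)$.

Call an element of $R$ or of $\bO[S]$ \emph{extremal} if, for some $d$, it is
homogeneous of degree $d$ and has $T_e$-weight $d\epsilon$. The extremal elements
of $R$ span the subring $R' = \Sym(\fh \otimes w)$, and $(R')^I$ is the polynomial
ring $\bO[s_2, \ldots, s_n]$. Choose a basis of $\fg^e$ consisting of weight
vectors for $T_e$ and $\lambda$. By~\eqref{eqn:OS}, it is a set of polynomial
generators for $\bO[S]$. Let $E \subset \bO[S]$ be the polynomial ring on the
extremal generators. The number of these in degree $d$ is
\[
n_d = \text{the rank of the $d\epsilon$-weight space of $\fg^e(d-2)$}.
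\]

\begin{lem}\label{lem:extremal}
The map $\bO[S] \to R$ restricts to a finite homomorphism
$E \to \bO[s_2, \ldots, s_n]$ that is surjective over $K$. In particular,
$n_d \ge 1$ for $2 \le d \le n$.
\end{lem}
\begin{proof}
The image of $E$ is spanned by $I$-invariant extremal elements, so it lies in
$(R')^I$. Let $q: R \to R'$ be the ring homomorphism that is the identity on $R'$
and kills the other weight spaces of $R_1$. The composition
$\bO[S] \to R \to R'$ is finite, and it kills every nonextremal generator. So its
image is the image of $E$. Thus $R'$, and hence $(R')^I$, is finite over $E$.
Over $K$, the image is $q(B \otimes K) = (R')^I \otimes K$.
\end{proof}

We now show that $E$ has no further generators. Weight vectors of this kind also
play a role in the study of slices over $\C$ in~\cite{fjls:generic}.

\begin{lem}\label{lem:count}
We have $n_d = 1$ for $2 \le d \le n$, and $n_d = 0$ for $d > n$.
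\end{lem}
\begin{proof}
We may compute over $\Kb$. Let $L$ be the Levi subgroup attached to $e$. Its type
is given in the third column of Table~\ref{tbl:pieces}, and in each case $e$ is
regular in $\fl$. Let $M$ be the centralizer in $G$ of the torus
$(\ker \epsilon)^\circ \subset T_e$. By Lemma~\ref{lem:extremal}, the characters
$2\epsilon, \ldots, n\epsilon$ occur in $\fg$. In particular, $M \ne L$, so $L$ is
a maximal Levi subgroup of $M$.

Extend a set of simple roots of $L$ to one of $M$ by adding a root $\alpha$,
chosen so that $\delta = \alpha|_{T_e}$ is a positive rational multiple of
$\epsilon$. Let $M_1$ be the simple factor of $M$ containing $\alpha$, and let $c$
be the coefficient of $\alpha$ in its highest root. The weights of $T_e$ on $\fg$
that are positive multiples of $\epsilon$ are $\delta, 2\delta, \ldots, c\delta$.
The weight space $\fg_{d\delta}$ is the sum of the root spaces of $M_1$ for the
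roots in which $\alpha$ has coefficient $d$. Since $2\epsilon$ and $3\epsilon$
both occur, we have $\epsilon = a\delta$ for an integer $a \ge 1$, and then
$c \ge an \ge 3$. Hence $M_1$ is of exceptional type.

In six of the nine cases, $L$ is a maximal Levi subgroup of $G$. Then $M_1 = G$,
and the type of $L$ determines $\alpha$. If $L$ is of type $2A_2+A_1$ in $E_7$ or
$E_8$, then $M$ has semisimple rank $6$, so it is of type $E_6$. If $L$ is of type
$2A_2+2A_1$ in $E_8$, then $M$ has semisimple rank $7$. As $E_7$ has no Levi
subgroup of type $2A_2+2A_1$, the group $M$ is of type $E_6+A_1$. In these last
three cases, $M_1$ is of type $E_6$, and $c \ge 3$ forces $\alpha$ to be the
trivalent node.

The pairs $(M_1,\alpha)$ are thus the ones in Table~\ref{tbl:levels}, where roots
are numbered as in Bourbaki. In each case $c = n$. Hence $\epsilon = \delta$, and
$n_d = 0$ for $d > n$.

Let $[j]$ denote the irreducible $\fsl_2$-module of dimension $j$. Then $n_d$ is
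the multiplicity of $[d-1]$ in $\fg_{d\delta}$, under a principal $\fsl_2$ of $\fl$
containing $e$. Each $\fg_{d\delta}$ is an irreducible $L$-module, whose highest
weight is the highest root of $M_1$ with $\alpha$-coefficient $d$. Its restriction
to the principal $\fsl_2$ is recorded in Table~\ref{tbl:levels}. (The entry
$[17]+[9]+[1]$ is the restriction of a $27$-dimensional representation of $E_6$.)
We have
\[
\Lambda^2[4] = [5]+[1], \qquad \Lambda^2[5] = [7]+[3], \qquad
\Lambda^2[6] = [9]+[5]+[1].
\]
By the Clebsch--Gordan rule, $[d-1]$ occurs exactly once in each entry of the
column for $\fg_{d\delta}$.
\end{proof}

\begin{table}
\begin{center}
\begin{tabular}{|c|c|l|c|c|c|c|c|}
\hline
$M_1$ & $\alpha$ & $L \cap M_1$ & $c$ & $\fg_{2\delta}$ & $\fg_{3\delta}$ &
$\fg_{4\delta}$ & $\fg_{5\delta}$ \\
\hline
$G_2$ & $\alpha_1$ & $A_1$ & $3$ & $[1]$ & $[2]$ & & \\
$E_6$ & $\alpha_4$ & $2A_2+A_1$ & $3$ & $[3]\otimes[3]$ & $[2]$ & & \\
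$E_7$ & $\alpha_3$ & $A_5+A_1$ & $3$ & $\Lambda^2[6]$ & $[2]$ & & \\
$E_8$ & $\alpha_7$ & $E_6+A_1$ & $3$ & $[17]+[9]+[1]$ & $[2]$ & & \\
$F_4$ & $\alpha_3$ & $A_2+\tilde A_1$ & $4$ & $[3]\otimes[3]$ & $[2]$ & $[3]$ & \\
$E_8$ & $\alpha_5$ & $A_4+A_3$ & $5$ & $[5]\otimes\Lambda^2[4]$ &
$[5]\otimes[4]$ & $\Lambda^2[5]$ & $[4]$ \\
\hline
\end{tabular}
\end{center}
\caption{Weight spaces of $T_e$ as $\fsl_2$-modules}
\label{tbl:levels}
\end{table}

\begin{proof}[Proof of Proposition~\ref{prop:equal}]
We may assume that $n \ge 3$. By Lemmas~\ref{lem:extremal} and~\ref{lem:count},
\[
E \otimes k \to k[s_2, \ldots, s_n]
\]
is a finite graded homomorphism between two polynomial rings, each with one
generator in every degree from $2$ to $n$. It is injective because the two
domains have the same Krull dimension. It is then bijective because they have the
same Hilbert series. By Nakayama's lemma, $E \to \bO[s_2, \ldots, s_n]$ is
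surjective. So $s_d \in \bO[Y]$ for $2 \le d \le n$.

Fix such a $d$, and let $\Sigma = \{ f \in \Sym^d W \mid \psi_d(f) \in \bO[Y]\}$.
It contains $w^d$. It is stable under $\fsp(W)$, because $\bO[Y]$ contains $B_2$
and is closed under the bracket. Let $\bar\Sigma$ be its image in $\Sym^d W_k$.
A transvection in $\Sp(W_k)$ has the form $1 + \tau$, where $\tau \in \fsp(W_k)$
and $\tau^2 = 0$. Since $d < p$, it acts on $\Sym^d W_k$ by
$\sum_{j=0}^d \partial_\tau^j/j!$, where $\partial_\tau$ is the derivation induced
by $\tau$. Thus $\bar\Sigma$ is stable under all transvections, and hence under
$\Sp(W_k)$. It therefore contains the $d$th power of every vector in $W_k$. These
powers span $\Sym^d W_k$, again because $d < p$. By Nakayama's lemma,
$\Sigma = \Sym^d W$. The proposition now follows from~\eqref{eqn:generators}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts~\eqref{it:smooth} and~\eqref{it:covers} are
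Propositions~\ref{prop:tP-smooth} and~\ref{prop:subcovers}. Since $|I|$ is a unit
in $\bO$, Proposition~\ref{prop:equal} gives an isomorphism of schemes
\[
Y_k = \Spec\, (R \otimes k)^I \simeq
\prod_{i=1}^r \bigl(\fh_k^{\oplus 2m_i}/\fS_n\bigr).
\]
In particular, $Y_k$ is reduced and normal. The morphism
$G_k \times Y_k \to X_k$ is smooth, with image $P$. So the open subscheme of $X_k$
supported on $P$ is reduced, and hence is the variety $P$, and it is normal.
Since $\tP/F$ is the normalization of $P$, we get $\tP/F \simeq P$. Together with
part~\eqref{it:smooth} and~\eqref{eqn:stab}, this proves part~\eqref{it:normal}.

The slice in part~\eqref{it:slice} is $Y_k$. It is the quotient of a vector space
by a finite subgroup of the special linear group of order prime to $p$, so it is
Gorenstein~\cite{watanabe}. The ring $k[G_k \times Y_k]$ is a direct summand of a
regular ring, so it is strongly F-regular~\cite{hh}. Both properties descend along
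the smooth surjection $G_k \times Y_k \to P$.

Finally, in characteristic $0$, the theorem follows from Theorem~\ref{thm:char0}
and the proofs of Propositions~\ref{prop:subcovers} and~\ref{prop:tP-smooth},
applied over $\Kb$.
\end{proof}

The image of $G \times Y \to X$ is open, and we have just identified its special
fiber. This gives one more consequence.

\begin{cor}
The closure in $\fg$ of a special nilpotent orbit over $K$ has a $G$-stable open
subscheme, flat over $\bO$, whose scheme-theoretic fibers over $\Kb$ and $k$ are
the corresponding special pieces. \qed
\end{cor}

\end{document}
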